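\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title{Global controllability of the $3d$ MHD equations in bounded domains by a localized mechanical force}
\author{Claude}
\date{Autonomous unpublished manuscript}
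\maketitle

\begin{abstract}
We show that the three-dimensional incompressible MHD equations with no-slip, perfectly conducting walls are globally approximately controllable, in any time, by a mechanical force supported in an arbitrary open set. No control acts in the induction equation. The only obstructions are the conservation of magnetic fluxes and the absence of a seed field. The proof combines a dynamo inside the control region with fast multipole flows that enlarge this region. These flows are treated by Stokes theory near the wall and by weighted Sobolev estimates away from it.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the control of the incompressible magnetohydrodynamic (MHD) equations
\begin{equation}\label{MHD}
\begin{aligned}
\partial_tu-\nu\Delta u+u\cdot\nabla u-B\cdot\nabla B+\nabla \pi&=f,\\
\partial_tB-\eta\Delta B-\curl(u\times B)&=\curl g,\\
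\dv u=\dv B&=0,
\end{aligned}
\end{equation}
in a bounded domain $\Omega\subset\R^3$ with no-slip, perfectly conducting walls:
\begin{equation}\label{BC}
u=0,\qquad B\cdot\mathbf n=0,\qquad \mathbf n\times\curl B=0\qquad\text{on }\partial\Omega .
\end{equation}
The viscosity $\nu>0$ and the resistivity $\eta>0$ are fixed. The mechanical force $f$ and the electromotive force $g$ may act only in a small open set $\omega$. One asks which states can be approached in a prescribed time from a given large initial state.

Without a magnetic field, this is a question of J.-L. Lions \cite{Lions}, which was answered very recently \cite{HLZ,STG}. For MHD it has, to our knowledge, remained open even when both controls are allowed. The closest result, due to Rissel and Wang \cite{RW}, requires slip conditions and controls on both fields, and in general it adds a pressure-like term to the induction equation.

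We solve the problem for \eqref{MHD}--\eqref{BC}, and we show that one can take $g=0$ whenever the initial magnetic field is not identically zero. In other words, stirring the fluid in a small ball turns any seed field into an approximation of any field with the same fluxes. Our standing assumptions are:
\begin{itemize}
\item $\Omega$ is bounded and connected, with $C^\infty$ boundary and arbitrary topology;
\item $\omega$ is an open ball whose closure lies in $\Omega$.
\end{itemize}
Every nonempty open subset of $\Omega$ contains such a ball.

\subsection{Functional formulation}

Let $H$ be the space of solenoidal $L^2$ fields tangent to $\partial\Omega$, and let $P$ be the orthogonal projection onto $H$. Unlabelled norms and scalar products are those of $L^2$. For states $z=(u,B)$ we use the spaces
\[
\cH=H\times H,\qquad \cV=\cH\cap(H^1_0\times H^1),\qquad
\cW=\{z\in\cV\cap H^2:\ \mathbf n\times\curl B|_{\partial\Omega}=0\}.
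\]
The operator $\cA z=(-\nu P\Delta u,-\eta\Delta B)$ with domain $\cW$ is self-adjoint and nonnegative, has compact resolvent, and has form domain $\cV$. The norms $\|z\|_\cV=\|(1+\cA)^{1/2}z\|$ and $\|z\|_\cW=\|(1+\cA)z\|$ are equivalent to those of $H^1$ and $H^2$. With
\[
Q(z,\tilde z)=\big(P(u\cdot\nabla\tilde u-B\cdot\nabla\tilde B),\,-\curl(u\times\tilde B)\big),
\]
the system becomes
\begin{equation}\label{abs}
z'+\cA z+Q(z,z)=F,
\end{equation}
where $F=(Pf,\curl g)$, $f\in L^2_tL^2$ and $g\in L^2_tH^1_0$. A \emph{strong solution} is a solution in
\[
X_T=L^2(0,T;\cW)\cap H^1(0,T;\cH)\subset C([0,T];\cV).
\]
Strong solutions are unique and exist locally for data in $\cV$. When $F=0$ they are smooth on $(0,T]\times\overline\Omega$. These facts are classical; see \cite{ST}.

Finally, let $K=\{h\in H:\curl h=0\}$, and let $\Pi$ be the orthogonal projection onto $K$. By definition, the orthogonal complement $K^\perp$ in $H$ is the closure of $\curl C_c^\infty(\Omega)$. The space $K$ is finite dimensional, and it is trivial if $\Omega$ is simply connected. The field $\Pi B$ records the fluxes of $B$ through the cross-sections of the handles of $\Omega$.

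\subsection{Main results}

\begin{theorem}\label{main}
Let $z_0=(u_0,B_0)$ and $z_1=(u_1,B_1)$ belong to $\cV$, and assume that
\begin{equation}\label{hyp}
B_0\not\equiv0,\qquad \Pi B_0=\Pi B_1 .
\end{equation}
For all $T>0$ and $\delta>0$ there is $f\in C_c^\infty((0,T)\times\omega)$ such that \eqref{MHD}--\eqref{BC}, with $g=0$ and initial state $z_0$, has a strong solution on $[0,T]$ satisfying
\[
\|u(T)-u_1\|_{H^1}+\|B(T)-B_1\|_{H^1}<\delta .
\]
If $B_0\equiv0$ and $\Pi B_1=0$, the same holds with an additional control $g\in C_c^\infty((0,T)\times\omega)$.
\end{theorem}

Both conditions in \eqref{hyp} are needed, as the next elementary statement shows. The closure of the reachable set is therefore determined for every initial state in $\cV$.

\begin{proposition}\label{obst}
For every strong solution of \eqref{MHD}--\eqref{BC}, $\Pi B(t)$ is constant. If $g=0$, then $B(t)\equiv0$ either for all $t$ or for no $t$.
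\end{proposition}

\begin{proof}
For the first claim, test the induction equation with $h\in K$ and use $u\times B+g\in H^1_0$.

Let $g=0$ and $A=1-\eta\Delta$. Then $\|B'+AB\|\le c(t)\langle AB,B\rangle^{1/2}$, where $c=C(1+\|u\|_{H^2})\in L^2_t$. By Gronwall's lemma a vanishing field stays zero. Conversely, we argue as in \cite{BT}. While $B\not\equiv0$, the quotient $q=\langle AB,B\rangle/\|B\|^2$ satisfies $q'\le c^2q/2$, and $(\log\|B\|)'\ge-q-c\sqrt q$. Hence $B$ cannot vanish in finite time.
\end{proof}

\subsection{Remarks}

Theorem \ref{main} is an approximate controllability result. With $g=0$, exact null controllability is false by Proposition \ref{obst}. The theorem is also specific to three dimensions. In a simply connected planar domain one has $B=\nabla^\perp\psi$, where $\psi$ solves an advection-diffusion equation with Dirichlet data, so no mechanical force can increase $\|\psi\|$. This is Zeldovich's antidynamo argument.

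Global control of viscous fluids goes back to Coron's return method \cite{Coron}. Coron, Marbach and Sueur \cite{CMS} treated Navier slip conditions, and with Zhang \cite{CMSZ} they treated a no-slip rectangle up to a small distributed force. Lions' problem for the Navier--Stokes equations was solved by Huang, Liu and Zhuo \cite{HLZ} and in \cite{STG}. We use neither paper. Our argument also applies when there is no magnetic field, and we claim no novelty for that case.

For viscous MHD, local exact controllability with controls in both equations was studied in \cite{BHPS,Badra}. Rissel and Wang \cite{RW} proved small-time global approximate controllability under coupled Navier slip conditions, with boundary controls meeting every component of the boundary. They remove the extra pressure-like term in certain planar settings. For boundary control of ideal MHD, see \cite{KNV}. In all of these works the magnetic field is controlled directly.

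Our treatment of the wall resembles the one used by Bardos, Nguyen, Nguyen and Titi \cite{BNNT} for the inviscid limit, following \cite{Maekawa,KVW}. They split the flow into a part near the boundary, governed by the Stokes semigroup, and an interior part, governed by Sobolev energy estimates. The splitting works because interior vorticity, however rough, induces near the wall an analytic velocity whose modes decay exponentially. We use a similar decay quantitatively. The control cancels the lowest modes, and the remaining ones are too small to create a boundary layer (Lemma \ref{screen} and Proposition \ref{linear}). This leaves us free to drive the interior very hard.

The dynamo step is a version of the $\alpha$-effect \cite{Parker,SKR}. As in the works of Parker \cite{Parker} and Backus \cite{Backus}, brief motions alternate with periods of diffusion. Rigorous results on field growth, with flows prescribed or forced in the whole domain, include \cite{GV,Rowan}. The successive enlargement of the set of controls follows Agrachev and Sarychev \cite{AS}, and the transport of velocity modulo gradients is the impulse formulation \cite{Oseledets}.

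Section \ref{sec2} shows that the force can imitate an electromotive force in $\omega$. Sections \ref{sec3} and \ref{sec4} show that the two controls in a ball can imitate both controls in the ball of twice the radius, and then iterate this step.

\section{MHD equations in the control region}\label{sec2}

\subsection{Stability of approximate solutions}

Write $\nn z=\|z\|_{L^\infty_t\cV}+\|z\|_{L^2_t\cW}$. The $L^6\times L^3$ H\"older inequality gives
\begin{equation}\label{bil}
\|Q(z,\tilde z)\|\le C\Big(\|z\|_\cV\|\tilde z\|_\cV^{1/2}\|\tilde z\|_\cW^{1/2}
+\|\tilde z\|_\cV\|z\|_\cV^{1/2}\|z\|_\cW^{1/2}\Big).
\end{equation}

\begin{lemma}\label{stab}
Let $Q:\cW\times\cW\to\cH$ be any bilinear map satisfying \eqref{bil}. Let $M:\cV\to\cH$ be bounded and linear, with $|\langle Mv,(1+\cA)v\rangle|\le C\|v\|_\cV^2$ on $\cW$. For each $L$ there are $\delta_L,C_L>0$ with the following property. If $T\le L$, $\nn w\le L$, $a\in L^\infty(0,T)$, $\|a\|_{L^1}\le1$, and
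\[
d:=\|v_0\|_\cV+\|G\|_{L^2(0,T;\cH)}\le\delta_L,
\]
then the problem
\[
v'+\cA v+aMv+Q(w+v,w+v)-Q(w,w)=G,\qquad v(0)=v_0,
\]
has a solution $v\in X_T$ with $\nn v\le C_Ld$.
\end{lemma}

\begin{proof}
Testing with $(1+\cA)v$ and using Young's inequality, we get
\[
\frac d{dt}\|v\|_\cV^2+\|v\|_\cW^2\le
C\big(1+|a|+\|w\|_\cV\|w\|_\cW+\|w\|_\cV^4+\|v\|_\cV^4\big)\|v\|_\cV^2+C\|G\|^2 .
\]
Gronwall's lemma gives $\nn v\le C_Ld$ as long as $\|v\|_\cV\le1$, hence on $[0,T]$ if $\delta_L$ is small. The estimate holds for the Galerkin approximations built on the eigenfunctions of $\cA$, and compactness gives a solution.
\end{proof}

Thus, if $w$ solves an equation up to a small error $-G$, then $w+v$ solves it exactly. The lemma does not require $w$ to be continuous in time. We take $M=0$ unless stated otherwise.

\subsection{Reachable states and jumps}

For $T\ge0$, we write $z^\sharp\in\cR_T(z)$ if there are strong solutions $z_j$ on intervals $[0,t_j]$, with $z_j(0)=z$, $g=0$ and forces in $L^2((0,t_j)\times\omega)$, such that $t_j\to T$ and $z_j(t_j)\to z^\sharp$ in $\cV$. Let $\cV^*=\{(u,B)\in\cV:B\not\equiv0\}$. We call $\zeta\in\cV$ a \emph{jump} if $z+\zeta\in\cR_0(z)$ for all $z\in\cV^*$. Three rules hold.
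\begin{enumerate}
\item[(R1)] If $z_j\in\cR_{t_j}(z)$, $t_j\to T$ and $z_j\to z^\sharp$ in $\cV$, then $z^\sharp\in\cR_T(z)$.
\item[(R2)] If $z^\sharp\in\cR_{T_1}(z)$, then $\cR_{T_2}(z^\sharp)\subset\cR_{T_1+T_2}(z)$.
\item[(R3)] If $z\in\cV^*$, $z^\sharp\in\cR_T(z)$ and $\zeta$ is a jump, then $z^\sharp+\zeta\in\cR_T(z)$.
\end{enumerate}
Rule (R1) is a diagonal argument. Rule (R2) follows from continuous dependence on the initial state, given by Lemma \ref{stab}. For (R3), the states $z_j(t_j)$ approximating $z^\sharp$ lie in $\cV^*$ by Proposition \ref{obst}. We make the jump at these states and use (R2) and (R1). In particular, a sum of jumps is a jump.

A state is called \emph{smooth} if it belongs to $\cW\cap C^\infty(\overline\Omega)$.

\begin{lemma}\label{generic}
Suppose that $z+\zeta\in\cR_0(z)$ for every smooth state $z=(u,B)$ with $B\ne0$ almost everywhere. Then $\zeta$ is a jump.
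\end{lemma}

\begin{proof}
Let $z(t)$ be the unforced solution starting from a state in $\cV^*$. By (R1) and (R2), it suffices to show that $B(t_0)\ne0$ almost everywhere for each small $t_0>0$.

We use \cite[Theorem 4.1]{ESS}, with time reversed and rescaled. It states that if a smooth vector function satisfies $|\partial_tB-\eta\Delta B|\le C(|B|+|\nabla B|)$ near $(t_0,x_0)$ and vanishes there to infinite order in $(t,x)$, then $B(t_0,\cdot)=0$ near $x_0$.

Let $Z$ be the set of points of $\Omega$ where $B(t_0)$ and all its spatial derivatives vanish. The induction equation is linear and homogeneous with smooth coefficients, so all space-time derivatives of $B$ vanish on $\{t_0\}\times Z$. Hence $Z$ is open as well as closed. Since $B(t_0)\not\equiv0$, the set $Z$ is empty. A smooth function vanishes to infinite order at almost every point of its zero set, so the zero set of $B(t_0)$ is null.
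\end{proof}

For an open set $O\subset\Omega$, put
\[
E(O)=\{(\curl\xi_1,\curl\xi_2):\ \xi_1,\xi_2\in C_c^\infty(O;\R^3)\}.
\]
We also fix the vector potential $\Gamma y=\curl(-\Delta_{\R^3})^{-1}(1_\Omega y)$ for $y\in H$. It satisfies $\curl\Gamma y=y$ in $\Omega$, and $\Gamma$ is bounded from $H\cap H^j(\Omega)$ to $H^{j+1}_{\rm loc}(\Omega)$ for $j\ge0$.

\subsection{Helical stirring}

For a solenoidal field $X\in C_c^\infty(\omega)$ and a smooth solenoidal field $B$, let $B^s$ be the push-forward of $B$ by the flow of $X$. Thus
\begin{equation}\label{frozen}
\partial_sB^s=\curl(X\times B^s),\qquad B^0=B .
\end{equation}

\begin{lemma}\label{stir}
If $z=(u,B)$ is smooth, then $(u+X,B)$ and $(u,B^1)$ belong to $\cR_0(z)$.
\end{lemma}

\begin{proof}
On $[0,\eps]$, the path $w=(u+tX/\eps,B)$ solves \eqref{abs} with $f=X/\eps$, up to the error $\cA w+Q(w,w)$. This error is $O(\eps^{1/2})$ in $L^2_t\cH$, and Lemma \ref{stab} gives the first claim.

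For the second, take $0\le a\in C_c^\infty(0,\eps)$ with integral one. Set $s(t)=\int_0^ta$ and $M(y,b)=(0,-\curl(X\times b))$. Since $X$ has compact support, integration by parts gives
\[
\Big|\int(X\cdot\nabla b-b\cdot\nabla X)\cdot(b-\eta\Delta b)\Big|\le C\|b\|_{H^1}^2 ,
\]
so $M$ is admissible in Lemma \ref{stab}. The path $w=(u,B^{s(t)})$ satisfies $w'+aMw=0$. The lemma therefore provides a solution $\tilde z=(y,b)$ of
\[
\tilde z'+\cA\tilde z+aM\tilde z+Q(\tilde z,\tilde z)=0,\qquad\tilde z(0)=z,
\]
with $\nn{\tilde z-w}=O(\eps^{1/2})$. The pair $(y+aX,b)$ solves the induction equation with $g=0$. In the momentum equation, all terms containing $X$ are supported in $\omega$, and we take their sum as $f$.
\end{proof}

\begin{lemma}\label{twist}
Let $k$ be a unit vector, $q\in C_c^\infty(\omega;\R)$ and $\iota=\pm1$. There are solenoidal fields $X_\delta\in C_c^\infty(\omega)$ for which $B^1=B+\curl\xi_\delta$, where $\xi_\delta$ is smooth and supported in $\supp q$, and
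\[
\xi_\delta\to\frac\iota2\,q^2(B\cdot k)k\qquad\text{uniformly as }\delta\to0 .
\]
\end{lemma}

\begin{proof}
Rotate the coordinates so that $k=e_3$. Let $\theta=x_3/\delta^2$ and $e(\theta)=(\cos\theta,\iota\sin\theta,0)$. Then $e_3\times e'=-\iota e$ and $e\times e'=\iota e_3$. Put
\[
X=X_\delta=-\iota\delta^3\curl(qe)=\delta qe-\iota\delta^3\nabla q\times e .
\]
Since $X=O(\delta)$ and $X_3=O(\delta^3)$, both $x$ and $\theta$ change by $O(\delta)$ along a trajectory of duration one. With the subscript $h$ denoting the first two components,
\[
\partial_3X_h=\delta^{-1}qe'+O(\delta),\qquad
|\nabla_hX_h|+|\partial_3X_3|=O(\delta),\qquad \nabla_hX_3=O(\delta^3).
\]
The value $b(s)$ of $B^s$ along a trajectory solves $\dot b=(b\cdot\nabla)X$. In terms of $c=\delta b_h$, this gives
\[
\dot c=qe'b_3+O(\delta)(|c|+|b_3|),\qquad \dot b_3=O(\delta)(|c|+|b_3|),\qquad c(0)=O(\delta).
\]
By Gronwall's lemma, $c$ and $b_3$ are bounded. Hence $b_3=B_3+O(\delta)$ and $c=sqB_3e'+O(\delta)$. It follows that $\delta B^s=sqB_3e'+O(\delta)$, uniformly in $x$ and in $0\le s\le1$, and so
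\[
X\times B^s=\iota s\,q^2B_3e_3+O(\delta).
\]
By \eqref{frozen}, we may take $\xi_\delta=\int_0^1X\times B^s\,ds$.
\end{proof}

\subsection{Resistive smoothing}

The fields in Lemma \ref{twist} have size $\delta^{-1/2}$, and only their potentials converge. We remove the oscillations by holding the fluid at rest around them while they diffuse.

\begin{lemma}\label{smooth}
Let $z\in\cV$, and let $z^\sharp=(u^\sharp,B^\sharp)$ be smooth. Let $\xi_j$ be smooth fields supported in a fixed compact set $\Sigma\subset\omega$, with $\|\xi_j\|\to0$. If $z^\sharp+(0,\curl\xi_j)\in\cR_0(z)$ for all $j$, then $z^\sharp\in\cR_0(z)$.
\end{lemma}

\begin{proof}
Choose $\chi_1,\chi_2\in C_c^\infty(\omega)$ with $\chi_1=1$ near $\Sigma$ and $\chi_2=1$ near $\supp\chi_1$. The operator
\[
Sy=y-\curl(\chi_2\Gamma y)
\]
is bounded on $H\cap H^i$ for $i=0,1,2$. Moreover, $Sy=0$ on $\supp\chi_1$ and $Sy=y$ outside $\omega$.

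Using the heat semigroup on $\R^3$, set
\[
b_j=\curl(\chi_1e^{\eta t\Delta}\xi_j),\qquad
r_j=(\partial_t-\eta\Delta)b_j=-\eta\curl\big([\Delta,\chi_1]e^{\eta t\Delta}\xi_j\big).
\]
The support of $\nabla\chi_1$ is at positive distance from $\Sigma$, so $\sup_t\|r_j\|\le C\|\xi_j\|$. Also $\|b_j(t)\|_{H^1}\le Ct^{-1}\|\xi_j\|$ for $t\le1$. Choose $t_j\to0$ so slowly that $b_j(t_j)\to0$ in $H^1$.

On $[0,t_j]$, consider the auxiliary system
\[
\begin{aligned}
\partial_ty-\nu P\Delta y+P(y\cdot\nabla y-b\cdot\nabla b)&=0,\\
\partial_tb-\eta\Delta b-\curl(Sy\times b)&=-r_j,
\end{aligned}
\qquad (y,b)(0)=z^\sharp .
\]
Its bilinear term satisfies \eqref{bil}. Lemma \ref{stab} with $w=z^\sharp$ gives, for large $j$, a solution with $(y,b)(t_j)\to z^\sharp$ in $\cV$.

Put $u=Sy$ and $B=b+b_j$. Since $u\times b_j=0$, this pair solves the induction equation with $g=0$. It solves the momentum equation with
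\[
f=(\partial_t-\nu\Delta)(u-y)+(u\cdot\nabla u-y\cdot\nabla y)-(B\cdot\nabla B-b\cdot\nabla b),
\]
which is square integrable and supported in $\omega$. This solution starts from $(Su^\sharp,B^\sharp+\curl\xi_j)$, and its final state tends to $(Su^\sharp,B^\sharp)$.

The field $Su^\sharp-u^\sharp$ is solenoidal and belongs to $C_c^\infty(\omega)$. By Lemma \ref{stir}, we can add it at the start and subtract it at the end. Rules (R1) and (R2) complete the proof.
\end{proof}

\begin{proposition}\label{dynamo}
Every element of $E(\omega)$ is a jump.
\end{proposition}

\begin{proof}
Lemmas \ref{generic} and \ref{stir} cover the elements $(\curl\xi,0)$. Since jumps can be added, it remains to treat $(0,\curl(\beta k))$, where $\beta\in C_c^\infty(\omega;\R)$ and $|k|=1$.

Let $z=(u,B)$ be smooth. By Lemmas \ref{stir}, \ref{twist} and \ref{smooth},
\begin{equation}\label{alpha}
\big(u,\ B+\curl(\alpha\,(B\cdot k)k)\big)\in\cR_0(z)
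\end{equation}
whenever $\alpha=\pm q^2/2$ with $q\in C_c^\infty(\omega)$. This operation leaves $B\cdot k$ unchanged. Every $\alpha\in C_c^\infty(\omega)$ equals $(q_+^2-q_-^2)/2$, where $q_\pm=(\chi\pm\alpha)/\sqrt2$ and $\chi\in C_c^\infty(\omega)$ is one on $\supp\alpha$. Two successive operations thus give \eqref{alpha} for all such $\alpha$.

Now assume that $B\ne0$ almost everywhere. By Fubini's theorem, for almost every unit vector $k$ we have $B\cdot k\neq0$ almost everywhere. For such $k$, put
\[
\alpha_j=\frac{\beta\,B\cdot k}{(B\cdot k)^2+1/j}.
\]
Then $\alpha_jB\cdot k\to\beta$ in $L^2$, and Lemma \ref{smooth} gives $z+(0,\curl(\beta k))\in\cR_0(z)$. By (R1) this holds for every $k$, and Lemma \ref{generic} applies.
\end{proof}

\section{Linear estimates around a multipole flow}\label{sec3}

Let $D(x,r)$ denote an open ball, and $D_r=D(0,r)$. In this section both controls act in $D_1$, and $D_\Lambda\subset\Omega$ for a large $\Lambda$ defined in \eqref{param}. We construct a flow that carries the contents of $D_2$ into $D_1$ and back.

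The large parameter is an integer $\ell$, and we put $\lambda=e^\ell$. All statements are made for sufficiently large $\ell$. Constants $C$ may depend on everything except $\ell$. The constants $C_0,C_1,N_0$ and the exponent $N$ are \emph{absolute}. In particular, they do not depend on the data or on the parameters $p,R,\Lambda$ below. The value of $N$ will be increased finitely many times.

\subsection{The multipole}

Let $P_\ell$ be the Legendre polynomial, and let
\[
\phi(x)=c_\ell\,|x|^{-\ell-1}P_\ell(x_3/|x|),\qquad c_\ell>0 .
\]
This function is harmonic for $x\ne0$, and $x\cdot\nabla\phi=-(\ell+1)\phi$.

\begin{lemma}\label{pole}
The constant $c_\ell$ can be chosen so that $|\nabla\phi|\ge1$ for $0<|x|\le3$ and
\begin{align}
|\nabla^j\phi(x)|&\le C(j)\lambda^{N_0}|x|^{-\ell} &&\text{for }|x|\ge\tfrac14,\ j\ge0,\label{decay}\\
|\nabla^2\phi|&\le C_1\big(\nabla\phi\cdot\nabla\arsinh(\ell\phi)+\ell\big)&&\text{for }|x|\ge\tfrac12 .\label{key}
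\end{align}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{hess}
|\nabla^2\phi|\le C_0\,\ell\,|\nabla\phi|/|x| .
\end{equation}
Use spherical coordinates $(r,\theta,\varphi)$, and write $y(\theta)=P_\ell(\cos\theta)$. Then $|\nabla\phi|=c_\ell r^{-\ell-2}((\ell+1)^2y^2+y'^2)^{1/2}$. Up to the factor $c_\ell r^{-\ell-3}$, the $rr$, $r\theta$ and $\varphi\varphi$ entries of the Hessian are
\[
(\ell+1)(\ell+2)y,\qquad-(\ell+2)y',\qquad y'\cot\theta-(\ell+1)y .
\]
The $r\varphi$ and $\theta\varphi$ entries vanish, and the trace is zero. So only $y'\cot\theta$ needs an estimate, and by symmetry we may assume $\theta\le\pi/2$. If $\theta\ge1/(\ell+1)$, then $\cot\theta\le\ell+1$. If $\theta\le1/(\ell+1)$, the equation $(y'\sin\theta)'=-\ell(\ell+1)y\sin\theta$ and the bound $|y|\le1$ give $|y'|\le\ell(\ell+1)\theta$. Since $y(0)=1$, we get $y\ge1/2$ and $|y'\cot\theta|\le2(\ell+1)^2y$. This proves \eqref{hess}.

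Gronwall's lemma along great circles now shows that, on the sphere $|x|=3$, the maximum of $|\nabla\phi|$ is at most $e^{\pi C_0\ell}$ times its minimum. Choose $c_\ell$ so that the minimum is one. Homogeneity gives the lower bound. Together with interior estimates for harmonic functions on $D(x,|x|/2)$, it also gives \eqref{decay}.

For \eqref{key}, put
\[
I=\nabla\phi\cdot\nabla\arsinh(\ell\phi)=\frac{\ell|\nabla\phi|^2}{\sqrt{1+\ell^2\phi^2}} .
\]
If $\ell|\phi|\ge1$, the inequality $\ell|\phi|\le|x||\nabla\phi|$ gives $\sqrt2\,I\ge\ell|\nabla\phi|/|x|$. If $\ell|\phi|\le1$ and $|x|\ge1/2$, then $\ell|\nabla\phi|/|x|\le\ell|\nabla\phi|^2+\ell\le\sqrt2\,I+\ell$. In both cases \eqref{hess} yields \eqref{key}.
\end{proof}

Inequality \eqref{key} bounds the strain by the derivative, along the flow, of a function of size $O(\ell)$. The total stretching will therefore be a power of $\lambda$, although the strain itself is already of that size.

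Let $p\ge2N_0+6$ be a number to be fixed in Section \ref{sec4}, and set
\begin{equation}\label{param}
\eps=\lambda^{-p},\qquad R=e^{N_0+2p},\qquad\Lambda=16R\,(20R)^{4p+2}.
\end{equation}
Fix $\vartheta\in C_c^\infty(\{1/4<|x|<\Lambda\})$ equal to one for $1/2\le|x|\le\Lambda/2$. Since $\curl(x\times\nabla\phi)=\ell\nabla\phi$, the solenoidal field
\[
V=\ell^{-1}\curl(\vartheta\,x\times\nabla\phi)
\]
equals $\nabla\phi$ for $1/2\le|x|\le\Lambda/2$.

Fix $s_0\in C_c^\infty(0,1)$ as follows. It rises monotonically from $0$ to $1$ and equals $1$ on an interval $I_+$. It then falls monotonically to $-1$, equals $-1$ on an interval $I_-$, and rises monotonically back to $0$. On $[0,\eps]$, define
\[
s(t)=s_0(t/\eps),\qquad a(t)=s'(t),\qquad U(t,x)=a(t)V(x).
\]
Then $\int|a|=4$, and $[0,\eps]$ splits into three intervals on each of which $a$ has one sign. By \eqref{decay}, for each fixed $j$,
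\begin{equation}\label{sizes}
|\nabla^jV|\le C\lambda^N\ \text{ on }\R^3,\qquad
|\nabla^jV|+|\nabla^j(\vartheta\phi)|\le C\eps^2\ \text{ for }|x|\ge R .
\end{equation}
In particular, $U$, $\partial_tU$ and their spatial derivatives are bounded outside $D_R$, uniformly in $\ell$.

For a vector field $m$ and $\kappa\in\{\nu,\eta\}$, write
\[
L_Um=U\cdot\nabla m+\sum_im_i\nabla U_i=\nabla(U\cdot m)-U\times\curl m,
\qquad \cL_\kappa=\partial_t-\kappa\Delta+L_U .
\]
The operator $\cL_\kappa$ is local and maps gradients to gradients. Moreover,
\begin{equation}\label{comm}
\curl\cL_\eta m=(\partial_t-\eta\Delta)\curl m-\curl(U\times\curl m).
\end{equation}
It thus governs both the velocity, modulo gradients, and the magnetic potential.

\subsection{Transport through the control ball}

\begin{lemma}\label{transport}
Let $m_0\in C_c^\infty(D_{R+1})$ and $\xi\in C_c^\infty(D_2)$ be vector fields independent of $\ell$. There is a smooth field $m$ on $[0,\eps]\times\R^3$, supported in $D_{R+2}$, such that
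\[
m(0)=m_0,\qquad m(\eps)=m_0+\xi,\qquad \partial_tm+L_Um=0\quad\text{for }|x|>\tfrac34,
\]
and $\|m(t)\|_{C^3}+\eps\|\partial_tm(t)\|_{C^0}\le C\lambda^N$.
\end{lemma}

\begin{proof}
Let $\Phi_s$ be the local flow of $\nabla\phi$ in $\{|x|>1/2\}$, for $|s|\le1$. Along a trajectory $\gamma$,
\[
\frac d{ds}|\gamma|^2=-2(\ell+1)\phi(\gamma),\qquad
\frac{d^2}{ds^2}|\gamma|^2=-2(\ell+1)|\nabla\phi(\gamma)|^2 .
\]
We need three facts.

(a) The function $|\gamma|^2$ is concave. An arc whose endpoints lie in $\{|x|\ge2/3\}$ therefore stays in that set.

(b) If $\gamma(0)\in D_2$ and $\ell\phi(\gamma(0))\ge-1$, then $\Phi_1(\gamma(0))$ is not defined. Indeed, while $\gamma$ is in $D_3$ we have $|\gamma(s)|^2\le4+4s-(\ell+1)s^2$. This bound is at most $8$ on $[0,1]$, so $\gamma$ cannot leave $D_3$, and it is negative at $s=1$. In the same way, $\Phi_{-1}$ is not defined on $D_2\cap\{\ell\phi\le1\}$.

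(c) On the domain of the flow, $|\nabla^j\Phi_s|\le C\lambda^N$ for $1\le j\le4$. Indeed, \eqref{key} and \eqref{decay} give $\int|\nabla^2\phi(\gamma)|\,ds\le N\ell+C$ on every arc of duration at most one. So the propagator of the variational equation between any two times is at most $C\lambda^N$. Each higher derivative solves the same equation, with a source that is polynomial in lower derivatives of $\Phi_s$ and derivatives of $\phi$. Duhamel's formula gives the claim by induction.

Choose a smooth cutoff $\chi$ that vanishes for $|x|\le2/3$ and equals one for $|x|\ge3/4$. For a field $v$, put
\[
\cT_sv(x)=\chi(x)\,D\Phi_{-s}(x)^{T}(\chi v)(\Phi_{-s}(x))
\]
where $\Phi_{-s}(x)$ is defined, and $\cT_sv(x)=0$ elsewhere. By (a), a nonzero value comes from an arc in $\{|x|\ge2/3\}$, and a limit of such arcs is again such an arc. The support of $(s,x)\mapsto\cT_sv(x)$ thus lies in the open domain of the flow, and this function is smooth whenever $\chi v$ is.

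If $v$ is supported in $D_{R+1}$, then $\cT_sv$ is supported in $D_{R+2}$, since $|\nabla\phi|<1$ outside $D_R$. By the formula for the pullback of a one-form, $(\partial_s+L_V)\cT_sv=0$ for $|x|>3/4$. Also $\cT_0v=\chi^2v$.

Take a smooth function $\beta$ with $\beta(\tau)+\beta(-\tau)=1$ and $\beta=0$ on $(-\infty,-1]$. Put $\xi_\pm=\beta(\pm\ell\phi)\xi$. Then $\xi=\xi_++\xi_-$ away from the origin, $\|\chi\xi_\pm\|_{C^3}\le C\lambda^N$, and $\cT_{\pm1}\xi_\pm=0$ by (b). Let $\mu_\pm$ be smooth functions going from $0$ to $1$, with $\mu_\pm'$ supported in $I_\pm$. Define
\[
m(t)=(1-\chi^2)\Big(m_0+\frac t\eps\xi\Big)
+\cT_{s(t)}\Big(m_0+\mu_+(t/\eps)\xi_++\mu_-(t/\eps)\xi_-\Big).
\]
The terms of $\partial_tm$ containing $\mu_\pm'$ vanish, because $s(t)=\pm1$ at those times. This gives the equation. The endpoint values follow from $s(0)=s(\eps)=0$, and the bounds follow from (c).
\end{proof}

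\subsection{Elliptic estimates near the boundary}

The Leray projection of an interior field has a harmonic tail that reaches the wall. We make this tail negligible by cancelling its first modes from within $D_1$. Fix $\rho\in C_c^\infty(D_1)$ with $0\le\rho\le1$ and $\rho=1$ on $D_{1/2}$.

\begin{lemma}\label{screen}
There are linear operators $\cP,\mathsf T,\mathsf E$, acting on $L^2$ fields $m$ supported in $D_{2R}$, such that $\cP m$ is solenoidal and compactly supported in $D_\Lambda$, and
\[
\cP m=m-\mathsf Tm+\mathsf Em+\text{a gradient},\qquad
\mathsf Tm\in C_c^\infty(D_1),\quad \mathsf Em\in C_c^\infty(D_\Lambda\setminus\overline{D_R}).
\]
Moreover, for $j=0,1,2$,
\[
\|\cP m\|_{H^j}\le C\lambda\|m\|_{H^j(\R^3)},\qquad
\|\mathsf Tm\|_{H^2}\le C\lambda\|m\|,\qquad\|\mathsf Em\|_{H^2}\le C\eps^2\|m\| .
\]
\end{lemma}

\begin{proof}
Let $n$ be the integer with $(20R)^{2n}\le\lambda<(20R)^{2n+2}$. Expand a polynomial $q$ of degree at most $n$ in products of Legendre polynomials on the cube $[-\frac14,\frac14]^3\subset D_{1/2}$. Laplace's integral gives $|P_i(\tau)|\le(1+2|\tau|)^i$ for $\tau\in\mathbb C$. Hence
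\begin{equation}\label{poly}
\sup_{y\in\mathbb C^3,\ |y|\le2R}|q(y)|\le C(n+1)^3(1+16R)^n\|q\|_{L^2(\rho\,dx)}
\le C(20R)^n\|q\|_{L^2(\rho\,dx)} .
\end{equation}
Define the vector polynomial $q_m$, of degree at most $n$, by requiring $\int\rho\,q_mq=\int mq$ for all such $q$. Put $\mathsf Tm=\rho q_m$. By \eqref{poly} and duality, $\|q_m\|_{L^2(\rho\,dx)}\le C(20R)^n\|m\|$. A second use of \eqref{poly}, with Cauchy's estimates, gives the bound on $\mathsf Tm$.

Let $\psi=\Delta_{\R^3}^{-1}(m-\mathsf Tm)$. For $|x|\ge\Lambda/2$, the kernel $|x-y|^{-1}$ and its $x$-derivatives extend to bounded holomorphic functions of $y$ on the complex ball $|y|\le\Lambda/8$. On $D_{2R}$ they therefore differ from their Taylor polynomials of degree $n$ by at most
\[
C(16R/\Lambda)^{n+1}\le C\lambda^{-2p-1}.
\]
The field $m-\mathsf Tm$ annihilates these polynomials. Hence $|\nabla^j\psi|\le C\eps^2\|m\|$ for $|x|\ge\Lambda/2$ and $j\le3$.

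Finally, take $\chi\in C_c^\infty(D_\Lambda)$ equal to one on $D_{\Lambda/2}$, and set
\[
\cP m=-\curl\curl(\chi\psi)=m-\mathsf Tm+[\Delta,\chi]\psi-\nabla\dv(\chi\psi),\qquad
\mathsf Em=[\Delta,\chi]\psi .
\]
The bound on $\mathsf Em$ has just been proved, and the bound on $\cP m$ is elliptic regularity.
\end{proof}

For time-dependent $m$, the lemma and \eqref{sizes} give
\begin{equation}\label{Pm}
P\cL_\nu\cP m=P\big(\cL_\nu m-\cL_\nu\mathsf Tm+\cL_\nu\mathsf Em\big),\qquad
\|\cL_\nu\mathsf Em\|\le C\eps^2\big(\|m\|+\|\partial_tm\|\big).
\end{equation}
The term $\cL_\nu\mathsf Tm$ is supported in $D_1$ and will be part of the control.

\subsection{Sobolev bounds away from the boundary}

Put $h=6C_1\arsinh(\ell\vartheta\phi)$. By \eqref{decay} and $p\ge2N_0+6$,
\begin{equation}\label{hb}
e^{|h|}\le C\lambda^N,\qquad|\nabla h|^2\le C/\eps .
\end{equation}
If $\sigma$ is a sufficiently large absolute power of $\lambda$, then
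\begin{equation}\label{lyap}
6|\nabla V|\le V\cdot\nabla h+6C_1\ell+2\sigma\rho\qquad\text{on }\R^3 .
\end{equation}
For $1/2\le|x|\le\Lambda/2$ this is \eqref{key}. On $D_{1/2}$ it holds by the choice of $\sigma$. For $|x|\ge\Lambda/2$, both $\nabla V$ and $V\cdot\nabla h$ tend to zero uniformly, by \eqref{sizes}.

\begin{lemma}\label{weighted}
Let $\kappa\in\{\nu,\eta\}$, $J\in\{1,2\}$ and $G\in L^2(0,\eps;H^{J-1}(\R^3))$. The solution of
\begin{equation}\label{damped}
\cL_\kappa m+\sigma|a|\rho\,m=G\quad\text{in }(0,\eps)\times\R^3,\qquad m(0)=0,
\end{equation}
satisfies
\[
\|m\|_{L^\infty_tH^J}+\|m\|_{L^2_tH^{J+1}}+\eps\|\partial_tm\|_{L^2_tH^{J-1}}\le C\lambda^N\|G\|_{L^2_tH^{J-1}} .
\]
\end{lemma}

\begin{proof}
The system is linear and parabolic, with bounded coefficients that are smooth in $x$. So only the estimate needs proof. For $0\le j\le J$, the tensor $Z=\nabla^jm$ solves
\[
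\partial_tZ+U\cdot\nabla Z-\kappa\Delta Z+\sigma|a|\rho Z=Y+\nabla^jG,
\]
where
\[
|Y|\le3|a||\nabla V||Z|+C\lambda^N|a|\sum_{i<j}|\nabla^im| .
\]
On an interval where $\pm a\ge0$, let $W=e^{\mp h}$, so that $U\cdot\nabla W=-|a|(V\cdot\nabla h)W$. Test the equation with $2WZ$. By \eqref{lyap}, the transport, the damping and the leading part of $Y$ contribute at most
\[
|a|\int\big(6|\nabla V|-V\cdot\nabla h-2\sigma\rho\big)W|Z|^2\le6C_1\ell|a|\int W|Z|^2 .
\]
Integrate by parts once in the diffusion term, and once in the term $\nabla^jG$ if $j\ge1$. Young's inequality and \eqref{hb} then give
\[
\begin{aligned}
\frac d{dt}\int W|Z|^2+\kappa\int W|\nabla Z|^2
&\le\Big((6C_1\ell+1)|a|+\frac C\eps\Big)\int W|Z|^2\\
&\quad+C\lambda^N\Big(|a|\sum_{i<j}\|\nabla^im\|^2+\|G\|_{H^{J-1}}^2\Big).
\end{aligned}
\]
Since $\int|a|=4$, the Gronwall factor on $[0,\eps]$ is at most $C\lambda^{24C_1}$. Inserting or removing the weight costs a factor $C\lambda^N$, and there are only three intervals. Induction on $j$ gives the first two bounds. The bound on $\partial_tm$ follows from \eqref{damped}.
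\end{proof}

\subsection{The linear problem in $\Omega$}

Define
\[
\cL(y,b)=\big(P\cL_\nu y,\ \partial_tb-\eta\Delta b-\curl(U\times b)\big).
\]
We write $F\simeq G$ if $F-G=(Pf,\curl g)$ for some $f\in L^2((0,\eps)\times D_1)$ and $g\in L^2(0,\eps;H^1_0(D_1))$.

\begin{proposition}\label{linear}
If $p$ exceeds an absolute constant, there is a linear map $\cS:L^2(0,\eps;\cH)\to X_\eps$ such that
\[
\cL\cS F\simeq F,\qquad(\cS F)(0)=0,\qquad\nn{\cS F}\le C\lambda^N\|F\|_{L^2_t\cH}.
\]
\end{proposition}

\begin{proof}
We first build an approximate inverse. Let $F=(F_1,F_2)$ have norm one. Take $\chi_0\in C_c^\infty(D_{R+2})$ equal to one on $D_{R+1}$, and set
\[
G_1=\chi_0F_1,\qquad G_2=\chi_0\Gamma F_2,\qquad F^i=(PG_1,\curl G_2),\qquad F^b=F-F^i .
\]

\emph{The part near the boundary.} Let $v^b=(y,b)$ solve $(v^b)'+\cA v^b=F^b$ with $v^b(0)=0$. Then $\nn{v^b}\le C$ and
\begin{equation}\label{errb}
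\cL v^b-F^b=-\big(P(U\times\curl y),\ \curl(U\times b)\big).
\end{equation}
Outside $D_R$, the fields $U\times\curl y$ and $\curl(U\times b)$ are $O(\eps^{1/2})$ in $L^2_tL^2$, by \eqref{sizes}.

In $D_{R+1}$, both $\curl y$ and $b$ solve homogeneous heat equations with zero initial data. For such a solution $Z$ and a cutoff $\chi\in C_c^\infty(D_{R+1})$, the local energy inequality reads
\[
\|\chi Z\|_{L^\infty_tL^2}+\|\chi\nabla Z\|_{L^2_tL^2}\le C\|Z\|_{L^2_tL^2(\supp\chi)} .
\]
Each application gains a factor $\eps^{1/2}$ in $L^2_tL^2$ on a smaller ball. Five nested cutoffs give $\|Z\|_{L^2_tH^1(D_R)}\le C\eps^2$. Since $|U|+|\nabla U|\le C\lambda^N/\eps$, the error \eqref{errb} has norm at most $C\lambda^N\eps^{1/2}$.

\emph{The interior part.} Let $m_1$ solve \eqref{damped} with $(\kappa,G,J)=(\nu,G_1,1)$, and let $m_2$ solve it with $(\kappa,G,J)=(\eta,G_2,2)$. Take $\chi_1\in C_c^\infty(D_{R+3})$ equal to one on $D_{R+2}$, and put
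\[
v^i=\big(\cP(\chi_1m_1),\ \curl(\chi_1m_2)\big).
\]
This pair is solenoidal and compactly supported in $\Omega$. By Lemmas \ref{screen} and \ref{weighted}, $v^i\in X_\eps$ and $\nn{v^i}\le C\lambda^N$. For each of the two solutions,
\[
\cL_\kappa(\chi_1m)=G-\sigma|a|\rho\,m+(U\cdot\nabla\chi_1)m-\kappa[\Delta,\chi_1]m .
\]
The damping term is compactly supported in $D_1$, so it is a control. The last two terms are supported outside $D_R$, and their $L^2_tH^{J-1}$ norm is at most $C\eps^{1/2}\|m\|_{L^\infty_tH^J}$. We use \eqref{Pm} in the first component and \eqref{comm} in the second. This shows that, up to controls, $\cL v^i-F^i$ has norm at most $C\lambda^N\eps^{1/2}$.

\emph{Conclusion.} The linear map $\cS_0F=v^b+v^i$ satisfies $\cL\cS_0F\simeq F+\mathcal EF$, where $\mathcal E$ is linear on $L^2(0,\eps;\cH)$ and $\|\mathcal E\|\le C\lambda^N\eps^{1/2}$. If $p>2N$, this norm tends to zero. We take $\cS=\cS_0(1+\mathcal E)^{-1}$.
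\end{proof}

\section{Nonlinear analysis}\label{sec4}

\subsection{Doubling the control ball}

\begin{proposition}\label{double}
There is an absolute constant $\Lambda$ with the following property. Let $D(x_0,\Lambda r)\subset\Omega$, let $z_0$ be a smooth state, and let $\zeta\in E(D(x_0,2r))$. Then there are times $\eps_\ell\to0$ and strong solutions $z_\ell$ on $[0,\eps_\ell]$, with controls
\[
f\in L^2_tL^2(D(x_0,r)),\qquad g\in L^2_tH^1_0(D(x_0,r)),
\]
such that $z_\ell(0)=z_0$ and $z_\ell(\eps_\ell)\to z_0+\zeta$ in $\cV$.
\end{proposition}

\begin{proof}
By translation and parabolic scaling, we may assume $x_0=0$ and $r=1$. We use the notation of Section \ref{sec3}. Write $z_0=(u_0,B_0)$ and $\zeta=(\curl\xi_1,\curl\xi_2)$.

\emph{The approximate solution.} Take $\chi\in C_c^\infty(D_{R+1})$ equal to one on $D_R$. Lemma \ref{transport} gives a field $m_1$ going from $\chi u_0$ to $\chi u_0+\curl\xi_1$, and a field $m_2$ going from $\chi\Gamma B_0$ to $\chi\Gamma B_0+\xi_2$. Define $w=(w_1,w_2)$ by
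\[
w_1=u_0+\frac t\eps\curl\xi_1+\cP\Big(m_1-\chi u_0-\frac t\eps\curl\xi_1\Big),\qquad
w_2=B_0+\curl(m_2-\chi\Gamma B_0).
\]
Then $w\in X_\eps$, $w(0)=z_0$, $w(\eps)=z_0+\zeta$ and $\nn w\le C\lambda^N$.

By \eqref{Pm}, up to a control and an error of size $C\lambda^N\eps$ in $L^\infty_tL^2$, the first component of $\cL w$ equals $P\cL_\nu(m_1+(1-\chi)u_0)$. Similarly, $w_2$ is the sum of $\curl m_2$ and $B_0-\curl(\chi\Gamma B_0)$. The fields $(1-\chi)u_0$ and $B_0-\curl(\chi\Gamma B_0)$ are independent of time and vanish in $D_R$, so their contributions to $\cL w$ are bounded. The terms $\partial_tm_i+L_Um_i$ are smooth and compactly supported in $D_1$, so they are controls. The remaining diffusion terms are $O(\lambda^N)$. Therefore
\[
\cL w\simeq G,\qquad\|G\|_{L^2_t\cH}\le C\lambda^N\eps^{1/2}.
\]

\emph{The remainder.} We seek a solution of the form $z=(U,0)+w+v$. Modulo gradients,
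\[
U\cdot\nabla U+U\cdot\nabla y+y\cdot\nabla U=L_Uy-(U+y)\times\curl U .
\]
Accordingly, put
\[
\mathcal J(y)=1_{\{|x|>1\}}\Big(a'\big(V-\nabla(\vartheta\phi)\big)-\nu\Delta U-(U+y)\times\curl U\Big).
\]
The part of the bracket in $D_1$ has been left out because it is a control. The bracket vanishes for $1<|x|<\Lambda/2$. So by \eqref{sizes}, $\mathcal J$ is affine in $y$ with coefficients bounded uniformly in $\ell$. The pair $z$ solves \eqref{abs} with controls in $D_1$ provided that
\begin{equation}\label{fix}
v=-\cS\Big(G+Q(w+v,w+v)+\big(P\mathcal J(w_1+v_1),0\big)\Big).
\end{equation}
By \eqref{bil} and H\"older's inequality in time,
\[
\|Q(v,\tilde v)\|_{L^2(0,\eps;\cH)}\le C\eps^{1/4}\nn v\,\nn{\tilde v}.
\]
Now fix $N$ larger than all the absolute exponents above. On the ball $\nn v\le1$, the right side of \eqref{fix} has norm and Lipschitz constant at most $C\lambda^{3N}\eps^{1/4}$.

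Choose $p>\max(12N,2N_0+6)$. This is possible because $N$ does not depend on $p$, and it makes $\Lambda$ in \eqref{param} absolute. For large $\ell$, the contraction principle gives a solution of \eqref{fix}, and $\nn v\to0$. This solution lies in the range of $\cS$, so $v\in X_\eps$ and $v(0)=0$. Since $U(0)=U(\eps)=0$, we obtain $z(0)=z_0$ and $z(\eps)=z_0+\zeta+v(\eps)$.
\end{proof}

\subsection{From jumps to distributed controls}

Let $\cF(O)$ be the closure of $E(O)+(PL^2(\omega)\times\{0\})$ in $\cH$.

\begin{lemma}\label{relax}
Let $O$ be open and connected, with $\omega\subset O\subset\Omega$.
\begin{enumerate}
\item[(i)] The space $\cF(O)$ contains $PL^2(O)\times\curl H^1_0(O)$. Moreover, $\cF(\Omega)=H\times K^\perp$.
\item[(ii)] Assume that all elements of $E(O)$ are jumps. If $z\in X_T$ solves \eqref{abs} with $F\in L^2(0,T;\cF(O))$ and $z(0)\in\cV^*$, then $z(T)\in\cR_T(z(0))$.
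\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $y\in H$ is orthogonal to $\curl C_c^\infty(O)$ and to $PL^2(\omega)$. Then $y$ is curl-free and solenoidal in $O$, hence harmonic there, and it vanishes in $\omega$. So $y=0$ in $O$, and $y$ is orthogonal to $PL^2(O)$. This settles the first component. The claims on the second follow from the definitions.

(ii) Approximating by step functions in time, we can make $F-(Pf,0)-Z'$ arbitrarily small in $L^2_t\cH$. Here $f\in L^2((0,T)\times\omega)$, and $Z$ is a Lipschitz path in a finite dimensional subspace of $E(O)$ with $Z(0)=0$. Put
\[
Z_n(t)=Z\big(\tfrac Tn\lfloor nt/T\rfloor\big),\qquad w=z-Z+Z_n .
\]
Then $Z_n\to Z$ uniformly in $\cW$. Between consecutive times $jT/n$,
\[
w'+\cA w+Q(w,w)-(Pf,0)=\big(F-(Pf,0)-Z'\big)+\cA(Z_n-Z)+Q(w,w)-Q(z,z).
\]
Choosing first $f$ and $Z$, and then $n$, we make the right side arbitrarily small while keeping $\nn w\le\nn z+1$.

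Lemma \ref{stab} gives $v\in X_T$, with $v(0)=0$ and $\nn v$ arbitrarily small, such that $w+v$ solves \eqref{abs} with right side $(Pf,0)$ on each subinterval. The discontinuities of $w+v$ belong to $E(O)$. By (R2) and (R3), its final value $z(T)+v(T)$ lies in $\cR_T(z(0))$. We conclude by (R1).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $O_*$ be the union of all open sets $O'\subset\Omega$ for which $E(O')$ consists of jumps. Applying a partition of unity to the potentials, we see that $E(O_*)$ consists of jumps. By Proposition \ref{dynamo}, $\omega\subset O_*$. Let $O$ be the component of $O_*$ that contains $\omega$. We claim that $O=\Omega$.

Suppose that $D(x,r)\subset O$ and $D(x,\Lambda r)\subset\Omega$. Let $z\in\cV^*$ be smooth and $\zeta\in E(D(x,2r))$. By Lemma \ref{relax}, the final states of the solutions in Proposition \ref{double} belong to $\cR_{\eps_\ell}(z)$. So $z+\zeta\in\cR_0(z)$ by (R1), and $\zeta$ is a jump by Lemma \ref{generic}. Hence $D(x,2r)\subset O$. Repeated doubling gives
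\[
D\big(x,\operatorname{dist}(x,\partial\Omega)/\Lambda\big)\subset O\qquad\text{for every }x\in O .
\]
It follows that $O$ is relatively closed in $\Omega$, which proves the claim.

Now assume \eqref{hyp}. For $0<T'<T$, the path
\[
z(t)=\Big(1-\frac t{T'}\Big)e^{-t\cA}z_0+\frac t{T'}\,e^{-(T'-t)\cA}z_1
\]
belongs to $X_{T'}$ and joins $z_0$ to $z_1$. Along it $\Pi B$ is constant, so $z'+\cA z+Q(z,z)$ takes values in $H\times K^\perp$. Lemma \ref{relax} with $O=\Omega$ gives $z_1\in\cR_{T'}(z_0)$.

By Lemma \ref{stab}, there are $\tau\in(0,T)$ and a neighborhood of $z_1$ such that every unforced solution starting in this neighborhood stays within $\delta/2$ of $z_1$, in the norm of the theorem, for a time $2\tau$. Take $T'=T-\tau$. We steer $z_0$ into the neighborhood at some time in $(T-2\tau,T)$, and then switch the force off. By Lemma \ref{stab} again, the force can be replaced by a nearby element of $C_c^\infty((0,T)\times\omega)$. This proves the first statement.

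Finally, let $B_0\equiv0$ and $\Pi B_1=0$. On a short initial interval, apply a small smooth $g$, compactly supported in $\omega$, with $\curl g\not\equiv0$. The strong solution exists by Lemma \ref{stab}. By the induction equation, $B(t_0)\not\equiv0$ for some $t_0<T$, while $\Pi B(t_0)=0$. We apply the first statement on $[t_0,T]$ and smooth both controls as above. \qed

\end{document}
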